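\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{plain}[theorem]{}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Ph}{\widehat{\Pi}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fI}{\mathfrak{I}}
\DeclareMathOperator{\Hom}{Hom}
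\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\inn}{inn}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{Local Systems and Gerbes over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth variety over a finite field. The theory of motives predicts that the semisimple $l$-adic local systems on $X$ whose Frobenius eigenvalues are Weil numbers, and their crystalline analogues, are the completions of one Tannakian category over $\Q$. We construct such a category without assuming any conjecture. For every closed point of $X$ we also construct a functor from it to the pseudomotives over the residue field, whose completion at each prime is the stalk functor.
\end{abstract}

\tableofcontents

\section*{Introduction}

Fix a smooth geometrically connected variety $X$ over a finite field $k$ of characteristic $p$. An \emph{$l$-adic coefficient object} on $X$ is a lisse $\Q_l$-sheaf if $l\neq p$, and an overconvergent $F$-isocrystal for the absolute Frobenius if $l=p$. Let $\sM_l(X)$ be the category of semisimple coefficient objects whose Frobenius eigenvalues at each closed point $x$ are Weil $q_x$-numbers, where $q_x=\#k(x)$. Let $\sT_l(X)$ be the subcategory of objects whose absolutely irreducible constituents have determinant of finite order. Both are Tannakian over $\Q_l$. Taking the stalk at $x$, and replacing its Frobenius by the semisimple part, gives a tensor functor
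\[
x_l^*\colon \sM_l(X)\to \sM_l(k(x)).
\]

The motivic conjectures predict that the categories $\sM_l(X)$ are the completions of a category of motives over $X$, and that the functors $x_l^*$ are the completions of a single functor. For $\sT_l(X)$, the existence of a category over $\Q$ is the ``motivic hope'' of Drinfeld (2018, 1.4.3 and Appendix E); see also Hui (2018, \S1.2).

When $X$ is a point, a category with the predicted completions is known. It is the category $\sM(k)$ of \emph{pseudomotives} of Langlands and Rapoport (1987), which comes with equivalences $w_l\colon\sM(k)_{(\Q_l)}\to\sM_l(k)$. Under the Tate and standard conjectures it is the category of motives over $k$ (Milne 1994). In positive dimension there are two kinds of earlier results. Drinfeld (2018), extending Chin (2004), showed that the Tannakian group of $\sT_l(X)$ is independent of $l$ over $\Qb$. Hui (2018) found a common form, over the field of coefficients, of the identity components of the monodromy groups of one compatible system. We prove the following.

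\begin{main}
There exist
\begin{enumerate}
\item a semisimple Tannakian category $\sM(X)$ over $\Q$,
\item a tensor equivalence $w_l\colon\sM(X)_{(\Q_l)}\to\sM_l(X)$ for every prime number $l$, including $l=p$, and
\item an exact tensor functor $x^*\colon\sM(X)\to\sM(k(x))$ for every closed point $x$ of $X$,
\end{enumerate}
such that
\[
w_l\circ x^*\approx x_l^*\circ w_l\qquad\text{for all $x$ and all $l$.}
\]
There is a Tannakian subcategory $\sT(X)$ of $\sM(X)$ such that every $w_l$ carries $\sT(X)_{(\Q_l)}$ onto $\sT_l(X)$.
\end{main}

The equivalences $w_l$ do not depend on $x$. Thus the Tate classes in the stalks acquire rational structures, common to all $l$ and compatible with tensor products and with morphisms defined on $X$ (\ref{tate}).

The proof rests on one observation. Each obstruction that we meet is dual to a cohomology group of a character module on which, by purity, complex conjugation acts as $-1$. Such an obstruction can be absorbed at the real place.

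This has a cost. We do \emph{not} prove that $\sT(X)$ can be polarized, and our construction involves choices at the real place, so it is not canonical. The obstruction to a polarized form is killed by $2$. Its vanishing is a reciprocity law of the kind conjectured by Drinfeld, and we leave it open. We do classify the forms of $\sT(X)$, and show that they all become equivalent over any totally imaginary number field (\ref{class}).

The paper is arranged as follows. In \S1 we recall the language of Galois gerbs, and in \S2 we prove the local-global principles that we need. In \S3 we cut Drinfeld's group into algebraic pieces and classify the gerbs attached to each piece. In \S4 we construct a global gerb with prescribed completions, and in \S5 the morphisms to it that give the stalks. In \S6 we assemble the pieces. Earlier work is discussed further in the notes that close the sections.

\subsection*{Notations and conventions}

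The letter $l$ denotes a prime number, possibly $p$, and $v$ a place of $\Q$. We fix embeddings $\Qb\to\Qb_v$, and write $\Gamma_v\subset\Gamma=\Gal(\Qb/\Q)$ for the decomposition groups and $\iota$ for complex conjugation. We write $R_l$ for the ring of integers of the maximal unramified extension of $\Q_l$ in $\Qb_l$. ``Almost all'' means all but finitely many.

A \emph{Weil $q$-number} is an algebraic number $\alpha$ such that $p^n\alpha$ is integral for some $n$ and all conjugates of $\alpha$ have absolute value $q^{m/2}$ for one integer $m$, the weight. They form a group $W(q)$. Frobenius elements are geometric.

Semisimple and reductive groups need not be connected. Extension of scalars of a Tannakian category is written $\sT_{(K)}$, and $\approx$ denotes isomorphism. Cochains of profinite groups are continuous.

\section{Review of Galois gerbs}

In this section $K$ is a field of characteristic zero and $\Gamma_K=\Gal(\Kb/K)$. For the facts recalled here, see Langlands and Rapoport (1987, \S2) and Deligne (1990).

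\begin{plain}\label{gerb}
A \emph{Galois gerb} over $K$ is an extension of topological groups
\[
1\to G(\Kb)\to E\to\Gamma_K\to1,
\]
where $G$ is a linear algebraic group over $\Kb$ and $G(\Kb)$ is discrete, subject to two conditions. An element above $\sigma$ acts on $G$ by a $\sigma$-semilinear automorphism; and over some open subgroup $\Gamma_{K'}$ the extension is the semidirect product defined by a $K'$-structure on $G$. A \emph{splitting} is a continuous homomorphic section.

For a finite group $\pi$, a \emph{$\pi$-gerb} is a Galois gerb with a continuous homomorphism $E\to\pi$ that identifies $G/G^\circ$ with $\pi$. The kernel $E_0$ of this homomorphism is a Galois gerb with group $G^\circ$. For $\Pi=\varprojlim\pi_n$, a \emph{$\Pi$-gerb} is the limit of a sequence of $\pi_n$-gerbs with surjective transition maps.

A \emph{morphism} from a $\Pi'$-gerb to a $\Pi$-gerb is a continuous homomorphism, algebraic on the groups, that lies over $\Gamma_K$ and over a given homomorphism $\Pi'\to\Pi$. Two morphisms, or two splittings, are \emph{conjugate} if they differ by conjugation by an element of $G^\circ(\Kb)$.
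\end{plain}

\begin{plain}\label{dict}
A representation of a $\Pi$-gerb $E$ is a finite-dimensional $\Kb$-vector space with a semilinear action of $E$ that has open stabilizers and is algebraic on $G$. The representations form a Tannakian category $\Rep(E)$ over $K$, whose objects of finite monodromy form $\Rep_K(\Pi)$.

Conversely, let $\sT$ be a countably generated Tannakian category over $K$ whose objects of finite monodromy are identified with $\Rep_K(\Pi)$. The forgetful functor extends to a $\Kb$-valued fibre functor on $\sT$. Its semilinear tensor automorphisms form a $\Pi$-gerb $E$, and $\sT$ is equivalent to $\Rep(E)$. An exact tensor functor that extends restriction along $\Pi'\to\Pi$ arises from a conjugacy class of morphisms of gerbs, and conjugate morphisms give isomorphic functors.
\end{plain}

\begin{plain}
For a gerb $E$ over $\Q$, pulling back to $\Gamma_v$ and extending the group from $\Qb$ to $\Qb_v$ gives a gerb $E(v)$ over $\Q_v$. Its category of representations is $\Rep(E)_{(\Q_v)}$. A morphism $s$ has localizations $s(v)$.
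\end{plain}

\section{Some local-global principles}

\subsection{Commutative groups}

For a finite $\Gamma$-module $C$, put $C^*=\Hom(C,\Qb^\times)$ and $A(C)=\Hom((C^*)^\Gamma,\Q/\Z)$.

\begin{lemma}\label{finite}
Suppose that $\iota$ acts trivially on $C$. Then $H^3(\Q,C)\to H^3(\R,C)$ is bijective, and there is an exact sequence
\[
H^2(\Q,C)\to\textstyle\bigoplus_v H^2(\Q_v,C)\to A(C).
\]
The group $A(C)$ is killed by $2$, and each summand $H^2(\Q_v,C)$ maps onto it.
\end{lemma}

\begin{proof}
The first sentence is part of the Poitou--Tate theorem (Milne 2006, I 4.10). The map on the summand at $v$ is dual to the map from $(C^*)^\Gamma$ to $(C^*)^{\Gamma_v}$ when $v$ is finite, and to the Tate group $\widehat H^0(\R,C^*)$ when $v=\infty$. As $\iota$ acts on $C^*$ by $-1$, the Tate group is the $2$-torsion of $C^*$. So all these maps are injective, and $(C^*)^\Gamma$ is killed by $2$.
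\end{proof}

\begin{lemma}\label{torus}
Let $T$ be a torus over $\Q$ with $T(\R)$ compact. The map
\[
H^r(\Q,T)\to\textstyle\bigoplus_{l}H^r(\Q_l,T)\qquad\text{(finite primes only)}
\]
is surjective for $r=1$ and injective for $r=2$.
\end{lemma}

\begin{proof}
Let $Y$ be the character group. As $\iota$ acts on $Y$ by $-1$, it is central in the image of $\Gamma$ and has no nonzero invariants. By inflation-restriction, $H^1(\Q,Y)\to H^1(\R,Y)$ is injective. Tate--Nakayama duality gives an exact sequence
\begin{multline*}
H^1(\Q,T)\to\textstyle\bigoplus_vH^1(\Q_v,T)\to\Hom(H^1(\Q,Y),\Q/\Z)\\
\to H^2(\Q,T)\to\textstyle\bigoplus_vH^2(\Q_v,T).
\end{multline*}
We have just shown that the summand $H^1(\R,T)$ maps onto the third term. Since $H^2(\R,T)=0$, both assertions follow.
\end{proof}

\subsection{Gerbs of compact type}

Let $E$ be a Galois gerb over $\Q$ whose group $I$ is connected and reductive. We say that $E$ is \emph{of compact type} if some element of $E(\infty)$ acts on $I_\C$ as the complex conjugation defined by a compact real form.

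\begin{proposition}\label{lg}
Let $E$ be of compact type, and let $s_l$ be a splitting of $E(l)$ for each prime number $l$.
\begin{enumerate}
\item The gerb $E$ has a splitting.
\item Suppose that $E$ has a splitting $s$ with $s(l)$ conjugate to $s_l$ for almost all $l$. Then it has a splitting $s'$ with $s'(l)$ conjugate to $s_l$ for all $l$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J$ be a $\Q$-form of $I$ on which $\Gamma$ has the outer action defined by $E$. Let $Z$ be its centre and $\Sigma$ a finite set of primes. Being an inner form of a compact group, $J_\R$ has a compact maximal torus. Hence $J$ has a maximal torus $T$ that is compact over $\R$ and elliptic over $\Q_l$ for $l\in\Sigma$ (Platonov and Rapinchuk 1994, Theorem 6.21 and \S7.1). For $l\in\Sigma$ the maps
\begin{equation}\label{ell}
H^1(\Q_l,T)\to H^1(\Q_l,J),\qquad H^1(\Q_l,T/Z)\to H^1(\Q_l,J/Z)
\end{equation}
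are surjective (Kottwitz 1986, 10.2).

(a) Fix a pinning of $I$. The elements of $E$ that preserve it form an extension of $\Gamma$ by $Z(\Qb)$. They define a quasi-split form $J$, and a section $(e_\sigma)$ of this extension has a $2$-cocycle $z$ with values in $Z$. Let $\Sigma$ be the finite set of $l$ at which the class of $z$ is nonzero, and choose $T$ as above.

For $l\in\Sigma$ write $s_l(\sigma)=g_\sigma e_\sigma$. The image of $(g_\sigma)$ in $J/Z$ is a cocycle. By (\ref{ell}) we may conjugate $s_l$ so that all $g_\sigma$ lie in $T$. Thus $z$ becomes zero in $H^2(\Q_l,T)$ for every $l$, and hence in $H^2(\Q,T)$ by (\ref{torus}). So the subextension $\bigcup_\sigma T(\Qb)e_\sigma$ of $E$ splits.

(b) Let $J$ be the form defined by $s$. The $s_l$ define classes in $H^1(\Q_l,J)$, trivial outside a finite set $\Sigma$. Choose $T$ as above and lift the classes to $H^1(\Q_l,T)$, taking $0$ outside $\Sigma$. By (\ref{torus}) the lifts come from a cocycle $(a_\sigma)$ of $\Gamma$ in $T$. Put $s'(\sigma)=a_\sigma s(\sigma)$.
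\end{proof}

\paragraph{Notes.}
Reduction to a torus that is anisotropic at one place goes back to Kneser and Harder. Proposition \ref{lg} is a variant of results of Kottwitz (1986, \S2) and Borovoi (1993). Hui (2018) also makes use of a torus that is anisotropic at a real place.

\section{The pro-semisimple completion}

\subsection{Drinfeld's theorem}

Fix a universal cover $\tilde X\to X$, with group $\Pi$. The objects of $\sT_l(X)$ with finite monodromy form $\Rep_{\Q_l}(\Pi)$.

We use the following theorem of Lafforgue, Deligne, Drinfeld, Abe, Esnault and Kedlaya (see Kedlaya 2020, Theorem 0.1.1). The Frobenius eigenvalues of an object of $\sT_l(X)_{(\Qb_l)}$ are Weil numbers of weight $0$; its Frobenius polynomials have coefficients in one number field; and it has a companion, that is, an object with the same Frobenius polynomials, at every other prime. There are only countably many simple objects (Esnault and Kerz 2012). So $\sT_l(X)$ has a $\Pi$-gerb $\fT_l$.

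For a pro-reductive group $G$, let $[G]$ be the affine quotient of $G$ by conjugation by $G^\circ$. Its geometric points are the $G^\circ$-classes of semisimple elements. Let $\tilde x$ be a closed point of $\tilde X$ above $x$, and let $n\geq1$. The $n$th power of the Frobenius on the stalk at $\tilde x$ defines a point of $[G]$ when $G$ is the group of $\fT_l$. We call these points the \emph{Frobenius classes}.

\begin{theorem}[Drinfeld]\label{dr}
There are a pro-semisimple group $\Ph$ over $\Qb$ with $\Ph/\Ph^\circ=\Pi$, and a Zariski-dense family of Frobenius classes in $[\Ph](\Qb)$ indexed by the pairs $(\tilde x,n)$, with the following properties.
\begin{enumerate}
\item The group $\Ph^\circ$ is a product of simply connected almost simple groups.
\item For every $l$, there is an isomorphism over $\Pi$ from $\Ph_{\Qb_l}$ to the group of $\fT_l$ that matches the Frobenius classes.
\item For every $\sigma\in\Gamma$, there is a $\sigma$-semilinear automorphism of $\Ph$ over $\Pi$ that fixes the Frobenius classes.
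\end{enumerate}
Moreover:
\begin{enumerate}
\setcounter{enumi}{3}
\item Let $G$ be a semisimple group over an algebraically closed field of characteristic zero, with $G^\circ$ simply connected. An automorphism of $G$ that acts trivially on $[G]$ is conjugation by an element of $G^\circ$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Drinfeld (2018): \S3 for (a), 1.4.1 and \S7 for (b), 1.4.2 for (c), and \S2 for (d). For $l=p$ he assumes that $X$ is a curve, because crystalline companions were not then known in general. Kedlaya (2020, Introduction) points out that they remove this restriction.\footnote{Here is the deduction. Let $V$ be an $\ell$-adic object, $\ell\neq p$, with group $G$, and let $V'$ be its $p$-adic companion, with group $G'$. Choose a smooth curve $Y\to X$ on which $V$ still has group $G$ (Drinfeld 2012, \S2). Distinct irreducible representations of $G$ stay irreducible and distinct on $Y$. By companions the same holds for $G'$, and so $V'|Y$ has group $G'$. The theorem for $Y$ gives an isomorphism $G\approx G'$ matching the Frobenius classes that come from $Y$. It takes each representation of a subgroup of finite index in $G$ to its companion, because this can be tested on the corresponding connected cover of $Y$. The characters of these representations separate the points on each component of $[G]$, so all Frobenius classes are matched. The isomorphisms with this property that respect given pinnings form a nonempty finite set, and we pass to the limit over $V$.}
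\end{proof}

\begin{plain}\label{blocks}
The group $\Pi\times\Gamma$ permutes the simple factors of $\Ph^\circ$. A representation of $\Ph$ has only finitely many $\Gamma$-conjugates, because its Frobenius traces lie in a number field. Hence the orbits are finite.

For an orbit $o$, let $H_o$ be the product of its members. Choose a representation $V_o$ of $\Ph$ that is faithful on $H_o$, trivial on the other factors, and isomorphic to its $\Gamma$-conjugates. We call the image $G_o$ of $\Ph$ in $\mathrm{GL}(V_o)$ a \emph{block}. Its identity component is $H_o$, and its component group $\pi_o$ is a finite quotient of $\Pi$.

The subcategory generated by $V_o$ descends to $\Q_l$, and so defines a quotient $\fT_{l,o}$ of $\fT_l$. As $\Ph^\circ=\prod_oH_o$, the gerb $\fT_l$ is the fibre product over $\Pi\times\Gamma_l$ of the gerbs $\fT_{l,o}\times_{\pi_o}\Pi$.
\end{plain}

\subsection{The gerbs attached to a block}

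From here until \S6 we fix a block, and write $G$, $H$, $\pi$, $V$, $\fT_l$ for $G_o$, $H_o$, $\pi_o$, $V_o$, $\fT_{l,o}$.

Fix a pinning of $H$. It gives $H$ the structure of a split group scheme over $\Z$. Let $Z$ be the centre of $H$, and let $N\subset G(\Qb)$ be the stabilizer of the pinning. Then $N$ is a finite group, an extension of $\pi$ by $Z$, and $G=HN$. A $\sigma$-semilinear automorphism that preserves the pinning is determined by $\sigma$ and by its action on $N$ and on the Dynkin diagram. Put
\[
C=Z^\pi,
\]
the group of elements of $H$ that are central in $G$.

Let $K$ be a number field or one of the fields $\Q_v$, so that $\Qb\subset\Kb$. Call a semilinear automorphism of $G_{\Kb}$ \emph{admissible} if it acts trivially on $\pi$ and fixes the Frobenius classes. By (\ref{dr}c,d), the admissible automorphisms above a given $\sigma\in\Gamma_K$ form one coset of the inner automorphisms by $H(\Kb)$. In particular, they define an action of $\Gamma$ on $C$.

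A \emph{$G$-gerb} over $K$ is a $\pi$-gerb $E$ with group $G_{\Kb}$ such that $E_0$ acts on $G_{\Kb}$ by admissible automorphisms. An isomorphism of $G$-gerbs is required to match the Frobenius classes. By (\ref{dr}d), it is conjugate to one that is the identity on $G$.

Through (\ref{dr}b), $\fT_l$ is a $G$-gerb over $\Q_l$. Indeed, the Frobenius on a stalk is an endomorphism of a $\Q_l$-linear functor, and so its class is fixed by $(\fT_l)_0$.

\begin{lemma}\label{f}
There are a finite Galois extension $L/\Q$, a model over $L$ of $G$ and its pinning with $N\subset G(L)$, and admissible automorphisms $f_\sigma$ $(\sigma\in\Gamma)$ preserving the pinning, such that $f_1=1$ and $f_{\tau\sigma}=f_\tau\circ\sigma$ for $\tau\in\Gamma$ and $\sigma\in\Gamma_L$.
\end{lemma}

\begin{proof}
Only finitely many linear automorphisms of $G$ preserve the pinning. By density, there is a finite set of Frobenius classes such that any of these automorphisms that fixes the set pointwise acts trivially on $[G]$. Choose $L$ so that $G$, the pinning, the points of $N$, and these classes are rational over $L$.

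Let $\sigma\in\Gamma_L$, and let $f$ be an admissible automorphism above $\sigma$ that preserves the pinning. Then $f\circ\sigma^{-1}$ acts trivially on $[G]$, so $\sigma$ itself is admissible. It remains to choose $f_\tau$ for $\tau$ in a set of coset representatives containing $1$.
\end{proof}

We are free to enlarge $L$ later.

\begin{proposition}\label{h2}
There is a class in $H^3(\Q,C)$ whose restriction to $K$ is zero if and only if a $G$-gerb over $K$ exists. When one exists, the isomorphism classes of $G$-gerbs over $K$ form a principal homogeneous space for $H^2(K,C)$, compatibly with extension of $K$.
\end{proposition}

\begin{proof}
Let $E$ be a $G$-gerb. On a small open subgroup of $\Gamma_K$, its local splitting induces the $f_\sigma$. Using coset representatives, extend this splitting to a continuous section $(e_\sigma)$ of $E_0$ such that $e_\sigma$ induces $f_\sigma$. Then $e_\sigma e_\tau=h_{\sigma,\tau}e_{\sigma\tau}$, where $h$ is a $2$-cochain with values in $Z$ and
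\begin{align}
f_\sigma f_\tau&=\inn(h_{\sigma,\tau})f_{\sigma\tau},\label{c1}\\
f_\sigma(h_{\tau,\upsilon})\,h_{\sigma,\tau\upsilon}&=h_{\sigma,\tau}\,h_{\sigma\tau,\upsilon}.\label{c2}
\end{align}
Conversely, a solution of (\ref{c1}) and (\ref{c2}) defines a $G$-gerb.

The automorphism $f_\sigma f_\tau f_{\sigma\tau}^{-1}$ is linear and admissible and preserves the pinning, so it is conjugation by an element of $Z$. It depends only on $\sigma|L$ and $\tau|L$. Hence (\ref{c1}) has solutions over $\Q$, and any two solutions differ by a $2$-cochain in $C$. For a solution of (\ref{c1}), the quotient of the two sides of (\ref{c2}) is a $3$-cocycle in $C$, which changes by a coboundary when the solution is changed. This gives the class in $H^3$.

Two solutions of both equations differ by a $2$-cocycle in $C$. The section $(e_\sigma)$ is unique up to a $1$-cochain in $C$, so the two gerbs are isomorphic exactly when this cocycle is a coboundary.
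\end{proof}

\begin{lemma}\label{real}
Let $U$ be a maximal compact subgroup of $G(\C)$, and let $\theta$ be the complex conjugation of $G_\C$ with fixed group $U$. Then $\theta$ is admissible, and so
\[
\fT_\infty=G(\C)\rtimes\langle\theta\rangle
\]
is a $G$-gerb over $\R$. The element $\iota$ acts trivially on $C$. Every semisimple element of a Frobenius class lies in some such $U$.
\end{lemma}

\begin{proof}
A semisimple element of a Frobenius class has eigenvalues of absolute value $1$ on $V$, so it lies in a maximal compact subgroup. The maximal compact subgroups are conjugate under $H(\C)$. Each of them meets every component of $G$ and contains the finite central subgroup $C$. Thus $U$ meets every Frobenius class, and $\theta$ fixes these classes, $\pi$, and $C$.
\end{proof}

\paragraph{Notes.}
The description of $G$ by a pinning and a finite group is taken from Drinfeld (2018, \S2). Proposition \ref{h2} is the Eilenberg--Mac\,Lane theory of extensions applied to it.

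\section{The global gerb}

\subsection{Almost all primes}

Let $E$ be a $G$-gerb over $\Q$, with $(e_\sigma)$ and $h$ as in the proof of (\ref{h2}). Enlarge $L$ so that $h$ is inflated from $\Gal(L/\Q)$. In this subsection $l$ is unramified in $L$ and does not divide $p\,|Z|$.

Put $G(R_l)=H(R_l)N$. Call a splitting $\sigma\mapsto g_\sigma e_\sigma$ of $E(l)_0$ \emph{integral} if $g_\sigma\in H(R_l)$ for all $\sigma$, and $g_\sigma=1$ for $\sigma$ in the inertia group. Conjugation by $H(R_l)$ preserves integrality.

Since $l\neq p$, we have $\fT_l=G_l(\Qb_l)\rtimes\Gamma_l$, where $G_l$ is the monodromy group over $\Q_l$. Let $t_l$ be the obvious splitting, and let $\rho_l\colon\Pi\to G_l(\Q_l)$ be the monodromy representation. The Schur index of a constituent of $V$ divides its dimension, so the sum of $(\dim V)!$ copies of $V$ descends to a faithful representation $V_l$ of $G_l$ over $\Q_l$. The $V_l$ form a semisimple compatible system with coefficients in $\Q$. Choose $\Pi$-stable lattices $\Lambda_l\subset V_l$.

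\begin{proposition}\label{int}
For almost all $l$, there is an isomorphism of $G$-gerbs $w_l\colon E(l)\to\fT_l$ such that $w_l^{-1}\circ t_l$ is integral and $w_l^{-1}$ maps the stabilizer of $\Lambda_l$ in $G_l(\Q_l)$ into $G(R_l)$.
\end{proposition}

We call such a $w_l$ \emph{integral}.

\begin{proof}
We use the following theorem of B\"ockle, Gajda and Petersen (2019, \S7.2). Take a semisimple compatible system with connected monodromy groups on a normal geometrically irreducible variety over a finite field, and take stable lattices in it. For almost all $l$, the schematic closure of the geometric monodromy in the automorphism group of the lattice is a semisimple group scheme.

Apply this on the cover of $X$ with group $\pi$. There the monodromy group is $G_l^\circ$, which is connected and semisimple. The geometric monodromy group is normal in it with commutative quotient, and so is all of it. Thus, for almost all $l$, the closure $\mathcal H_l$ of $G_l^\circ$ in $\mathrm{GL}(\Lambda_l)$ is semisimple over $\Z_l$.

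Such a group scheme is quasi-split, and has a $\Gamma_l$-stable pinning over $R_l$. Choose the identification (\ref{dr}b) so that it matches the pinnings. It then identifies $H(R_l)$ with $\mathcal H_l(R_l)$.

An element $g\in G_l(\Q_l)$ that stabilizes $\Lambda_l$ normalizes $\mathcal H_l$, so it moves the pinning to another pinning over $R_l$. The two are conjugate under $\mathcal H_l(R_l)$, because $R_l$ is strictly henselian and $l\nmid|Z|$. Hence $g\in H(R_l)N=G(R_l)$.

This applies to the elements of $\rho_l(\Pi)$, which meets every component of $G_l$. As also $Z\subset\mathcal H_l(R_l)$, the inertia group, acting through $t_l$, fixes $N$. It fixes the Dynkin diagram too. Therefore $t_l(\sigma)$ induces $f_\sigma$ when $\sigma$ is in the inertia group.

For general $\sigma\in\Gamma_l$, the automorphism induced by $t_l(\sigma)$ is admissible and preserves the pinning. So $z_\sigma t_l(\sigma)$ induces $f_\sigma$ for some $z_\sigma\in Z$. We can choose $z$ to be inflated from the unramified quotient $\Zh$ of $\Gamma_l$, with $z_1=1$. The cochain $h'$ attached to the section $(z_\sigma t_l(\sigma))$ is then inflated from $\Zh$, as is $h$. Their quotient is a $2$-cocycle of $\Zh$ in $C$, and $H^2(\Zh,C)=0$. After changing $z$ by a cochain of $\Zh$ in $C$, we have $h'=h$. Let $w_l$ be the identity on $G$ and send $e_\sigma$ to $z_\sigma t_l(\sigma)$.
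\end{proof}

\subsection{Existence and classification}

By (\ref{real}), the class in $H^3(\Q,C)$ of (\ref{h2}) vanishes over $\R$. By (\ref{finite}) it vanishes, so there is a $G$-gerb $E'$ over $\Q$. For each place $v$, let $c_v\in H^2(\Q_v,C)$ be the class that carries $E'(v)$ to $\fT_v$. By (\ref{int}), almost all $c_v$ are zero. Let
\[
\varepsilon\in A(C)
\]
be the image of $(c_v)$. It does not depend on $E'$, and $2\varepsilon=0$.

\begin{theorem}\label{exist}
Let $v_0$ be any place of $\Q$. There is a $G$-gerb $E$ over $\Q$ with $E(v)\approx\fT_v$ for all $v\neq v_0$. There is one with $E(v)\approx\fT_v$ for all $v$ if and only if $\varepsilon=0$.
\end{theorem}

\begin{proof}
By (\ref{finite}), the family $(c_v)$ comes from $H^2(\Q,C)$ if and only if $\varepsilon=0$, and we can always make it do so by changing $c_{v_0}$. Twist $E'$ by the resulting global class.
\end{proof}

Call $E$ a \emph{rational form} if $E(l)\approx\fT_l$ for all prime numbers $l$. Taking $v_0=\infty$, we see that rational forms exist.

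\begin{theorem}\label{class}
A rational form $E$ is determined up to isomorphism by $E(\infty)$. The isomorphism classes of rational forms make up a principal homogeneous space for
\[
\Ker\bigl(H^2(\R,C)\to A(C)\bigr).
\]
Any two rational forms become isomorphic over every totally imaginary number field.
\end{theorem}

\begin{proof}
By (\ref{finite}) and (\ref{h2}), it suffices to show that, for every number field $F$, a locally trivial class in $H^2(F,C)$ is zero. By Poitou--Tate duality, it suffices to show the same for $H^1(F,C^*)$.

The module $C^*$ is the module of $\pi$-coinvariants of the character group of $Z$. Over $F$ it is a sum of modules induced from finite extensions $F'$. Each is induced from a quotient $Y$ of the character group of the centre of one simple factor of $H$, and $\Gamma_{F'}$ acts on $Y$ through a subquotient $\Delta$ of the automorphism group of a connected Dynkin diagram. Thus the Sylow subgroups of $\Delta$ are cyclic. By the Chebotarev theorem, a locally trivial class in $H^1(F',Y)$ is inflated from $\Delta$ and is zero on every cyclic subgroup. It is therefore zero. Now apply Shapiro's lemma.
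\end{proof}

\paragraph{Notes.}
A polarization would give $E(\infty)\approx\fT_\infty$. So $\varepsilon=0$ is a reciprocity law, with a term for each $l$-adic theory, for the crystalline theory, and for the real place. Drinfeld (2018, Appendix E) conjectures laws of this kind, and we claim no novelty for the idea that one governs the polarized problem. The law holds trivially when $|Z|$ is odd, that is, for blocks of type $A_{2n}$, $E_6$, $E_8$, $F_4$ or $G_2$. We do not prove it in general. Hui (2018) obtains common forms of identity components at all finite primes, including those above $p$, under additional hypotheses on a Frobenius torus and on the field of coefficients.

\section{The stalk morphisms}

\subsection{The pseudomotivic gerb}

For a finite field $k'$ with $q'$ elements, let $P(q')$ be the group of multiplicative type over $\Q$ with character group $W(q')$. Let $\varphi\in P(q')(\Q)$ be the point at which each character $\alpha$ takes the value $\alpha$. Its powers are Zariski dense. The component group of $P(q')$ is $\Gal(\overline{k'}/k')=\Zh$, generated by $\varphi$. The identity component is a protorus $P$ that does not depend on $k'$. Its character group is $W(q')$ modulo roots of unity, and the part of weight $0$ of this group is a $\Q$-vector space.

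The category $\sM_l(k')$ has group $P(q')$, with $\varphi$ acting as the Frobenius. Its gerb is the push-out along $P\to P(q')$ of the gerb $\fP_l$ of $\varinjlim_{k'}\sM_l(k')$. For $l\neq p$, the usual fibre functor gives a splitting $u_l$ of $\fP_l$. For $l=p$, the gerb $\fP_p$ is the push-out of the gerb of isocrystals over $\overline k$ along the slope homomorphism.

\begin{plain}\label{pm}
There exist a gerb $\fP$ over $\Q$ with group $P$ and, for all $l$, isomorphisms $\fP(l)\to\fP_l$ that are the identity on $P$. This is due to Langlands and Rapoport (1987); for a proof that takes account of the passage to the limit over the quotient tori of $P$, see Milne (2003, Theorem 6.3). We fix these data.

Let $\fP(k')$ be the push-out of $\fP$ along $P\to P(q')$, and put $\sM(k')=\Rep(\fP(k'))$. The fixed isomorphisms give the equivalences $w_l\colon\sM(k')_{(\Q_l)}\to\sM_l(k')$. They are compatible with extension of $k'$.
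\end{plain}

\subsection{Existence of the stalk morphisms}

Fix a rational form $E$ and isomorphisms $w_l\colon E(l)\to\fT_l$, integral for almost all $l$. These choices will serve for all points. Let $x$ be a closed point of $X$, and choose $\tilde x$ above it. Its Frobenius $F\in\Pi$ defines a homomorphism $\Zh\to\Pi$. Through $w_l$ and (\ref{pm}), the functor $x_l^*$ defines a conjugacy class of morphisms
\[
s_l\colon\fP(k(x))(l)\to E(l)
\]
over $\Zh\to\pi$.

\begin{theorem}\label{stalk}
There is a morphism $s\colon\fP(k(x))\to E$ such that $s(l)$ is conjugate to $s_l$ for every prime number $l$.
\end{theorem}

We translate this into a question about splittings, and then prove three lemmas.

Let $\gamma\in G(\Qb)$ be a semisimple element in the Frobenius class of $(\tilde x,1)$. Its centralizer $I$ in $H$ is connected and reductive, because $H$ is simply connected (Steinberg 1968, \S8). Let $E_\gamma$ be the centralizer of $\gamma$ in $E_0$. As $E_0$ fixes the $H$-class of $\gamma$, the group $E_\gamma$ maps onto $\Gamma$. It is a Galois gerb with group $I$.

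The eigenvalues of $\gamma$ are Weil $q_x$-numbers of weight $0$, so there is a unique homomorphism $\nu\colon P(q_x)_{\Qb}\to G$ with $\nu(\varphi)=\gamma$. It is equivariant for the Galois action on the source and the action of $E_\gamma$ on the target, since both actions fix the generator. Thus $S=\nu(P)$ is a torus over $\Q$. It lies in the centre of $I$. Let $\fS$ be the push-out of $\fP$ along $P\to S$, and put
\[
\fI=(E_\gamma\times_\Gamma\fS)/S(\Qb),
\]
with $S$ embedded diagonally. This is a Galois gerb with group $I$. The following data are equivalent, over $\Q$ and over each $\Q_l$:
\begin{itemize}
\item a morphism $\fP(k(x))\to E$ sending $\varphi$ to $\gamma$;
\item a morphism $\fS\to E_\gamma$ extending the inclusion of $S$ in $I$;
\item a splitting of $\fI$.
\end{itemize}
Indeed, $\fP(k(x))$ is generated by $P(q_x)$ and $\fP$, and $\fP$ centralizes $\varphi$; and the graph of a morphism $\fS\to E_\gamma$ is the inverse image of a splitting of $\fI$.

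The element $s_l(\varphi)$ is semisimple and lies in the class of $\gamma$. After conjugating, we may suppose that $s_l(\varphi)=\gamma$. Then $s_l$ is a splitting of $\fI(l)$, well defined up to conjugacy.

\begin{lemma}\label{split}
The gerb $\fI$ is of compact type and has a splitting.
\end{lemma}

\begin{proof}
Choose $U$ and $\theta$ as in (\ref{real}) with $\gamma\in U$. Because $\theta$ is admissible, it is induced by an element of $E(\infty)_0$; this is so even if $E(\infty)$ is not isomorphic to $\fT_\infty$. That element centralizes $\gamma$, and its fixed group in $I(\C)$ is the compact group $I(\C)\cap U$. Hence $\fI$ is of compact type, and (\ref{lg}a) applies.
\end{proof}

\begin{lemma}\label{conj}
For almost all $l$, the following hold.
\begin{enumerate}
\item An element of $G(R_l)$ that is conjugate to $\gamma$ under $H(\Qb_l)$ is conjugate to it under $H(R_l)$.
\item Any two integral splittings of $E(l)_0$ that centralize $\gamma$ are conjugate under $I(\Qb_l)$.
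\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $L$ so that $\gamma\in G(L)$. The $H$-orbit $O$ of $\gamma$ is closed in $G$, the orbit map $H\to O$ is smooth and surjective, and $I$ is smooth and connected. These properties spread out over $\mathcal O_L[1/n]$ for some $n$, with $O$ replaced by its closure. Let $l\nmid n$.

An element as in (a) is an $R_l$-point of the closure of $O$. It lifts to $H(R_l)$ because $R_l$ is strictly henselian.

For (b), the centralizer $\mathcal I$ of $\gamma$ in $H_{R_l}$ is smooth with connected fibres. The first splitting descends $\mathcal I$ to $\Z_l$. The second differs from the first by a cocycle of $\Zh$ in $\mathcal I(R_l)$, which is a coboundary by Lang's theorem and Hensel's lemma.
\end{proof}

\begin{lemma}\label{aa}
Let $s$ be a splitting of $\fI$. Then $s(l)$ is conjugate to $s_l$ for almost all $l$.
\end{lemma}

\begin{proof}
Let $l\neq p$, and regard $s(l)$ and $s_l$ as morphisms $\fS(l)\to E_\gamma(l)$. Let $u$ be the splitting of $\fS(l)$ obtained from $u_l$. The two morphisms agree on $S$, which is central in $I$. So it suffices to show that the splittings $s_l\circ u$ and $s(l)\circ u$ of $E_\gamma(l)$ are conjugate. By (\ref{conj}b), it suffices to show that each is conjugate under $I$ to an integral splitting, for almost all $l$.

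Consider $s_l$. The stalk morphism to $\fT_l$ carries $u_l$ to $t_l$, and carries $\varphi$ to the semisimple part $\gamma_l$ of $\rho_l(F)$. The characteristic polynomial of $\rho_l(F)$ on $V_l$ is rational and independent of $l$. Hence $\gamma_l$ is given by one polynomial in $\rho_l(F)$, with rational coefficients, for all $l\neq p$. So $\gamma_l$ stabilizes $\Lambda_l$ for almost all $l$.

When $w_l$ is integral, it follows that $w_l^{-1}(\gamma_l)$ lies in $G(R_l)$ and is centralized by the integral splitting $w_l^{-1}\circ t_l$. By (\ref{conj}a) we can move it to $\gamma$ by an element of $H(R_l)$, and the splitting stays integral.

Now consider $s$. Let $m$ be the degree of a finite Galois splitting field of $S$. It kills $H^1(\Q_l,S)$ for every $l$. The characters of $S$ have weight $0$, and so are uniquely divisible in the character group of $P$. Therefore $P\to S$ factors as
\[
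P\to S\xrightarrow{\ m\ }S.
\]
Let $\fS'$ be the push-out of $\fP$ along the first arrow, so that $\fS$ is the push-out of $\fS'$ along $m$. Choose a continuous section $(d'_\sigma)$ of $\fS'$ with $d'_1=1$, and let $(d_\sigma)$ be its image in $\fS$.

For almost all $l$, the $2$-cocycle of $(d'_\sigma)$ on $\Gamma_l$ is inflated from $\Zh$ and has values in $S(R_l)$, and $H^2(\Zh,S(R_l))=0$. So $\fS'(l)$ has a splitting $\sigma\mapsto a_\sigma d'_\sigma$ with $a_\sigma\in S(R_l)$ and $a_\sigma=1$ on inertia. It differs from the splitting given by $u_l$ by a class in $H^1(\Q_l,S)$, and this class is killed by $m$. Hence $u$ is conjugate under $S$ to $\sigma\mapsto a_\sigma^md_\sigma$.

Write $s(d_\sigma)=g_\sigma e_\sigma$. The function $\sigma\mapsto g_\sigma\in H(\Qb)$ is locally constant, and $g_1=1$. For almost all $l$, it has values in $H(R_l)$ and is trivial on inertia, and $S(R_l)\subset H(R_l)$. Then $s(l)\circ u$ is conjugate to the integral splitting $\sigma\mapsto a_\sigma^mg_\sigma e_\sigma$.
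\end{proof}

\begin{proof}[Proof of Theorem \ref{stalk}]
By (\ref{split}) and (\ref{aa}), the hypotheses of (\ref{lg}b) hold for $\fI$ and the splittings $s_l$. The splitting that it provides is the required morphism.
\end{proof}

\paragraph{Notes.}
Langlands and Rapoport (1987) use morphisms from the pseudomotivic gerb to describe the points on Shimura varieties. There the target is given, and there is an obstruction at each point, the Kottwitz invariant. Theorem \ref{stalk} applies to arbitrary local systems because no condition is imposed at the real place. Lemma \ref{conj} is modelled on Kottwitz (1986, 7.1). That the transition maps between quotients of $P$ eventually kill $H^1$, as used in (\ref{aa}), is shown in Milne (2003, \S3).

\section{The category $\sM(X)$}

We restore the notation of (\ref{blocks}), so that $\fT_l$ is again the gerb of all of $\sT_l(X)$. Let $\fM_l$ be the gerb of $\sM_l(X)$. Let $\fP_l(k)$ be the gerb of $\sM_l(k)$, and put $q=\#k$.

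\begin{lemma}\label{prod}
The inclusion of $\sT_l(X)$ and the pull-back from $k$ define an isomorphism
\[
\fM_l\to\fT_l\times_{\Zh\times\Gamma_l}\fP_l(k).
\]
\end{lemma}

\begin{proof}
It suffices to check this on the groups (compare Drinfeld 2018, \S6). An absolutely irreducible coefficient object is the twist of one with determinant of finite order by a constant object of rank one (Deligne 1980, 1.3.4; for $l=p$ see Kedlaya 2022, \S1). If the object lies in $\sM_l(X)_{(\Qb_l)}$, the constant is a Weil $q$-number. So the two subcategories generate $\sM_l(X)$, and the map on groups is injective.

Both functors are fully faithful, since $X$ is geometrically connected, and the categories are semisimple. Hence the image maps onto each factor. By Goursat's lemma it is the fibre product of the factors over a common quotient. That quotient is pro-semisimple and commutative, hence profinite, and so it is a quotient of the component group $\Zh$ of $P(q)$. The image therefore contains the fibre product over $\Zh$.
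\end{proof}

\begin{proof}[Proof of the Main Theorem]
For each orbit $o$, choose a rational form $E_o$ by (\ref{exist}). Choose isomorphisms $E_o(l)\to\fT_{l,o}$ for all $l$, integral for almost all $l$ by (\ref{int}). Let $\fT$ be the fibre product over $\Pi\times\Gamma$ of the gerbs $E_o\times_{\pi_o}\Pi$, and put
\[
\fM=\fT\times_{\Zh\times\Gamma}\fP(k),\qquad
\sT(X)=\Rep(\fT),\qquad \sM(X)=\Rep(\fM).
\]
The group of $\fM$ is pro-reductive, so $\sM(X)$ is semisimple. By (\ref{blocks}), (\ref{pm}) and (\ref{prod}), the chosen isomorphisms combine to give isomorphisms $\fT(l)\to\fT_l$ and $\fM(l)\to\fM_l$. These define the equivalences $w_l$.

Let $x$ be a closed point, and choose $\tilde x$ above it. Theorem \ref{stalk} gives a morphism $\fP(k(x))\to E_o$ for each $o$, and these all lie over the same homomorphism $\Zh\to\Pi$. Together with the morphism $\fP(k(x))\to\fP(k)$ of extension of the base field, they define a morphism
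\[
\fP(k(x))\to\fM,
\]
and hence the functor $x^*$.

Fix $l$. Each component of the localization of this morphism is conjugate to the corresponding component of the morphism defined by $x_l^*$. The identity component of the group of $\fM$ is the direct product $\prod_oH_o\times P$. So the conjugating elements for the separate components form one element of it, and no $\varprojlim^1$ intervenes. The two morphisms are therefore conjugate, and $w_l\circ x^*\approx x_l^*\circ w_l$ by (\ref{dict}).
\end{proof}

\begin{corollary}\label{tate}
Let $M$ be an object of $\sM(X)$ and $x$ a closed point.
\begin{enumerate}
\item The characteristic polynomial of the Frobenius at $x$ on $w_l(M)$ lies in $\Q[t]$ and is independent of $l$.
\item The $\Q$-vector space $\mathcal R_x(M)=\Hom(\mathbf 1,x^*M)$ is a $\Q$-structure on the space of Frobenius-fixed vectors in $x_l^*w_l(M)$, for all $l$ at once. These structures are functorial in $M$ and are preserved by tensor products.
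\end{enumerate}
\end{corollary}

\begin{proof}
The polynomial in (a) is that of the endomorphism $\varphi$ of $x^*M$. For (b), the Main Theorem gives isomorphisms $\mathcal R_x(M)\otimes\Q_l\approx\Hom(\mathbf 1,x_l^*w_l(M))$, induced by an isomorphism of tensor functors.
\end{proof}

\section*{References}

\begin{list}{}{\setlength{\leftmargin}{2em}\setlength{\itemindent}{-2em}\setlength{\itemsep}{0pt}}
\item B\"ockle, G., Gajda, W., and Petersen, S. 2019. On the semisimplicity of reductions and adelic openness for $E$-rational compatible systems over global function fields. arXiv:1901.03654.
\item Borovoi, M. 1993. Abelianization of the second nonabelian Galois cohomology. \emph{Duke Math. J.} 72.
\item Chin, C. 2004. Independence of $\ell$ of monodromy groups. \emph{J. Amer. Math. Soc.} 17.
\item Deligne, P. 1980. La conjecture de Weil II. \emph{Publ. Math. IH\'ES} 52.
\item Deligne, P. 1990. Cat\'egories tannakiennes. In \emph{The Grothendieck Festschrift} II. Birkh\"auser.
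\item Drinfeld, V. 2012. On a conjecture of Deligne. \emph{Moscow Math. J.} 12.
\item Drinfeld, V. 2018. On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field. \emph{Adv. Math.} 327; arXiv:1509.06059.
\item Esnault, H., and Kerz, M. 2012. A finiteness theorem for Galois representations of function fields over finite fields (after Deligne). \emph{Acta Math. Vietnam.} 37.
\item Hui, C. Y. 2018. On the rationality of algebraic monodromy groups of compatible systems. arXiv:1805.08383.
\item Kedlaya, K. S. 2020. \'Etale and crystalline companions, II. arXiv:2008.13053, version of March 2026.
\item Kedlaya, K. S. 2022. \'Etale and crystalline companions, I. \emph{\'Epijournal G\'eom. Alg\'ebrique} 6; arXiv:1811.00204.
\item Kottwitz, R. E. 1986. Stable trace formula: elliptic singular terms. \emph{Math. Ann.} 275.
\item Langlands, R. P., and Rapoport, M. 1987. Shimuravariet\"aten und Gerben. \emph{J. Reine Angew. Math.} 378.
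\item Milne, J. S. 1994. Motives over finite fields. In \emph{Motives}, Proc. Sympos. Pure Math. 55, Part 1.
\item Milne, J. S. 2003. Gerbes and abelian motives. arXiv preprint.
\item Milne, J. S. 2006. \emph{Arithmetic Duality Theorems}, second edition.
\item Platonov, V., and Rapinchuk, A. 1994. \emph{Algebraic Groups and Number Theory}. Academic Press.
\item Steinberg, R. 1968. Endomorphisms of linear algebraic groups. \emph{Mem. Amer. Math. Soc.} 80.
\end{list}

\end{document}
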